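\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{depth}
\setlist[enumerate]{label=(\alph*),itemsep=1pt,topsep=3pt}

\title{Graph Coarsening in Polylogarithmic Space\\
with Applications to Planar Separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a coarsening scheme for $H$-minor-free graphs that never stores the
coarse graph. For a parameter $K$, it turns a graph of bounded degree into a
minor that is smaller by a factor of $K$. An adjacency list of the minor can be
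recomputed from $K$ adjacency lists of the graph, and a separator of the minor
yields a separator of the graph that is larger by a factor of $\sqrt K$. All
three bounds hold up to powers of $\log K$. Since the first two factors cancel,
the scheme can be iterated until one vertex remains.

As an application we obtain, for every $\eps>0$, a deterministic algorithm that
lists a balanced separator of size $O(n^{1/2+\eps})$ in $O(n^{1+\eps})$ time
using only $O(\log^2 n)$ bits. It applies to all planar and bounded-genus graphs
given with an embedding, and to all $H$-minor-free graphs of bounded degree
without one. With $O(n^\eps)$ bits the size drops to $\sqrt n\log^{O(1)}n$.
Earlier algorithms use $O(n)$ bits and linear time (Hammer, Kammer and Meintrup)
or about $\sqrt n$ bits and polynomial time (Imai et al.).

As a second application, connectivity in the same graphs can be decided
deterministically in $O(n^{1+\eps})$ time and $O(\log^2 n)$ bits.
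\end{abstract}

\section{Introduction}\label{sec:intro}

A graph may be available for reading and still be too large for an algorithm to
keep information about each of its $n$ vertices. Research on such inputs has
followed two directions. Space-efficient algorithms retain a linear or almost
linear running time and reduce the working memory to $O(n)$ bits, which suffices
for breadth-first search and connected components~\cite{EHK}. Sublinear-space
algorithms use much less memory and accept a large polynomial running time. The
best-known example is Reingold's connectivity algorithm~\cite{Reingold}. In this
paper we show that for two basic problems on planar graphs, finding separators
and deciding connectivity, almost linear time and polylogarithmic space can be
achieved by one algorithm.

A balanced separator is a set of vertices whose removal leaves components with
at most $n/2$ vertices. Planar graphs~\cite{LT} and, for every fixed graph $H$,
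$H$-minor-free graphs~\cite{AST} have balanced separators of size $O(\sqrt n)$.
Such separators can be found in linear time when memory is not
restricted~\cite{LT,BKLLM}. More generally, $O(n/\sqrt r)$ vertices suffice to
leave components with at most $r$ vertices; see Frederickson~\cite{Fred}. Grids
show that these bounds are tight.

Our starting point is the cloud decomposition of Hammer, Kammer and
Meintrup~\cite{HKM}. They partition a graph into connected sets of $O(\log n)$
vertices, called clouds, and derive a minor with $O(n/\log n)$ vertices. This
minor fits into $O(n)$ bits, and its separators translate into separators of the
input. For planar graphs they obtain separators of size $O(\sqrt{n\log n})$ in
linear time and $O(n)$ bits. The technique underlies their construction of
succinct encodings and later work on searching in such
encodings~\cite{Meintrup}. Two obstacles prevent it from using much less memory.
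The clouds are grown greedily, which requires a mark for every vertex. Moreover,
a separator of the minor is translated by taking whole clouds, so clouds of size
$K$ lead to separators of size $\sqrt{nK}$.

We present a cloud partition that overcomes both obstacles. Let $K$ be a
parameter, and ignore powers of $\log K$ and of the maximum degree. An
$H$-minor-free graph $G$ is partitioned into $n/K$ clouds, which define a
\emph{coarse minor} $G'$ with $n/K$ vertices. Neither the clouds nor $G'$ are
stored. Instead, any cloud and any adjacency list of $G'$ can be recomputed from
$K$ adjacency lists of $G$. In addition, every cloud has a \emph{guard}, a set of
$\sqrt K$ vertices that encloses it in a region of $K$ vertices. Separators are
translated by taking guards in place of clouds.

The key point is that the exponents in these bounds are exact. We iterate the
scheme $\log_K n$ times and simulate each graph on the previous one. If a list
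of $G'$ required $K^2$ lists of $G$, the simulation would take quadratic time.
With our bounds each level loses only a power of $\log K$, and for a large
constant $K$ these losses multiply to at most $n^\eps$. We obtain a deterministic
algorithm that lists a balanced separator of size $O(n^{1/2+\eps})$ in
$O(n^{1+\eps})$ time and $O(\log^2n)$ bits, that is, with $O(\log n)$ words of
memory. With $O(n^\eps)$ bits the size becomes $\sqrt n\log^{O(1)}n$. Both results
extend to every bound $r$ on the component size. We also decide $s$-$t$
connectivity and count components in $O(n^{1+\eps})$ time and $O(\log^2n)$ bits.

These results hold for $H$-minor-free graphs of bounded degree with arbitrarily
ordered adjacency arrays. They also hold for planar and bounded-genus graphs of
any degree if the arrays are ordered according to an embedding. Without an
embedding we can handle maximum degree $n^{o(1)}$ with $n^{o(1)}$ bits. In
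contrast to~\cite{HKM}, we do not cover graphs that have arbitrary degrees and
come without an embedding, and our running time is not strictly linear.

Separators in sublinear space were studied by Imai et al.~\cite{Imai}, with full
details given by Ashida et al.~\cite{Ashida}. They find planar separators of size
$O(\sqrt n)$ in polynomial time and $\sqrt n\log^{O(1)}n$ bits. Gupta, Jain and
Tewari~\cite{GJT} extend this to graphs of bounded genus, and Izumi and
Otachi~\cite{IO} use separators for depth-first search in sublinear space. We
know of no published polynomial-time algorithm that finds planar separators of
size $n^{1/2+\eps}$ with $o(\sqrt n)$ bits. For connectivity in general graphs,
Nisan~\cite{Nisan} and Reingold~\cite{Reingold} achieve polynomial time with
$O(\log^2n)$ and $O(\log n)$ bits, respectively. Kosowski's randomized
algorithm~\cite{Kosowski} takes time about $n^2/S$ on sparse graphs when $S$ bits
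are available, which is nearly quadratic for polylogarithmic $S$.

Several of our ingredients come from earlier work. The recursive simulation of
ever smaller graphs on landmark vertices goes back to Barnes and
Ruzzo~\cite{BR}. Partition oracles~\cite{HKNO,KSS} compute small parts of a
minor-free graph locally; the oracle of~\cite{KSS} does so at a cost polynomial
in the bound on the part size. Lenzen and Levi~\cite{LL} cut the trees of a
random Voronoi partition into clusters of about $K$ vertices, and compute a
cluster from about $K^2$ adjacency lists. We start from the same forest. To show
that about $K$ lists suffice in a minor-free graph, we combine the sampling
argument of Clarkson and Shor~\cite{CS} with the standard fact that contracting
Voronoi cells yields a minor (see, e.g.,~\cite{CKM}). Our guards rest on a
distinction between shallow and deep search trees, as in Lipton and
Tarjan~\cite{LT} and in the Voronoi-based algorithm of Gazit and
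Miller~\cite{GM}.

Section~\ref{sec:background} fixes the model and the notation.
Section~\ref{sec:framework} describes one level of coarsening.
Sections~\ref{sec:sep} and~\ref{sec:conn} iterate it to find separators and to
decide connectivity. Section~\ref{sec:general} treats graphs of unbounded degree.

\section{Background}\label{sec:background}

We use a word RAM with words of $\Theta(\log n)$ bits. The input is read-only, the
output is write-only, and only the working memory counts as space. All our
algorithms are deterministic; probability occurs only in the analysis. Graphs
are simple and undirected, are given by adjacency arrays, and need not be
connected. Vertex names are integers of $O(\log n)$ bits, and they are used to
break ties. To \emph{probe} a vertex is to obtain the list of its neighbors.
Logarithms are binary.

An \emph{$r$-separator} of $G$ is a set $S$ such that every component of $G-S$ has
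at most $r$ vertices. A \emph{balanced separator} is an $(n/2)$-separator. Our
separators do not fit into the working memory, so we \emph{list} them: their
vertices are written to the output one at a time, possibly with repetitions. All
our size bounds count the repetitions.

For a vertex or a set of vertices $S$, let $\Gamma^i(S)$ be the set of vertices
at distance at most $i$ from $S$, and let $\Gamma(S)=\Gamma^1(S)$. A
\emph{subtree} of a rooted forest is any nonempty vertex set that is connected in
the forest. Its \emph{top} is its vertex closest to the root. A \emph{dyadic
interval} is a set $\{i2^k,\dots,(i+1)2^k-1\}$ with integers $i,k\ge0$. Two dyadic
intervals are disjoint or nested, and every interval of integers in
$\{0,\dots,K-1\}$ is a disjoint union of $O(\log K)$ dyadic intervals.

Throughout, $H$ is a fixed graph with $h$ vertices, and constants may depend on
$H$. An $H$-minor-free graph has no $K_{h,h}$ minor, since contracting a perfect
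matching of $K_{h,h}$ gives $K_h$. We use Menger's theorem, Tur\'an's bound that a
graph with $m$ vertices and average degree at most $k$ has an independent set of
size at least $m/(k+1)$, and the following result.

\begin{lemma}[Mader~\cite{Mader}]\label{lem:mader}
There is an integer $d\ge1$, depending only on $H$, such that every
$H$-minor-free graph with $N$ vertices has at most $dN$ edges.
\end{lemma}

We write $\Delta\ge3$ for an upper bound on the degrees, and $K$ for an integer
parameter with $\Delta\le K\le n$. The notation $\Ot(x)$ stands for a quantity
bounded by $x\cdot(\Delta\log K)^{O(1)}$. In particular, it hides no factor that
depends on $n$.

\section{Graph Coarsening Framework for \texorpdfstring{$H$}{H}-Minor-Free Graphs}
\label{sec:framework}

In this section $G$ is an $H$-minor-free graph with $N\le n$ vertices and maximum
degree at most $\Delta$. Later, $G$ will itself be simulated, so probes are the
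expensive resource. We call a procedure \emph{local} if it uses $\Ot(K)$ probes,
$K^{O(1)}$ words, and $K^{O(1)}\log n$ time in addition to the probes. A local
procedure remembers the answers to its probes until it returns.

A component of $G$ is \emph{small} if it has fewer than $K$ vertices. At most $K$
probes show whether a given vertex lies in a small component. Small components
are left out of the coarse minor, and we denote by $V$ the set of all vertices
outside them.

We first define a spanning forest of $G[V]$. We then cut it into clouds,
construct the coarse minor, and finally show that every cloud has a guard.

\paragraph{The Voronoi forest.}
Let $T\subseteq V(G)$ be a set of \emph{landmarks}. For $v\in V$, let $\rho(v)$ be
the least $i$ such that $\Gamma^i(v)$ contains a landmark or has at least $K$
vertices. We call $v$ \emph{lost} if $\Gamma^{\rho(v)}(v)$ contains no landmark.
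Otherwise $\rho(v)=\dist(v,T)$. Put
\[
 W(v)=\Gamma^{\rho(v)-1}(v)\qquad\text{and}\qquad A(v)=\Gamma^{\rho(v)+2}(v),
\]
where $W(v)=\emptyset$ if $v$ is a landmark. Then $|W(v)|<K$ for all $v$. For a set
$S$ we write $W(S)$ and $A(S)$ for the unions over $v\in S$.

The \emph{Voronoi forest} $F$ has the landmarks in $V$ and the lost vertices as
roots. The parent of any other vertex $v$ is its smallest neighbor $u$ with
$\dist(u,T)=\dist(v,T)-1$. The vertices at distance less than $\dist(u,T)$ from
$u$ all lie in $W(v)$. Hence $u$ is not lost and $W(u)\subseteq W(v)$. It follows
that a lost vertex forms a tree on its own and has depth $0$. Every other vertex
$v$ has $\dep(v)=\rho(v)\le|W(v)|<K$.

The description of $T$ is the only information about this level that we store.
We find it by searching a small family of hash functions in the style of Carter
and Wegman~\cite{CW}. A \emph{pass} enumerates $V(G)$ and runs a local procedure
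at each vertex.

\begin{lemma}\label{lem:landmarks}
With $(K\log n)^{O(1)}$ passes and $K^{O(1)}$ words we can find a set $T$ for which
$F$ has $O((N/K)\log K)$ trees. The set is described by $O(\log K)$ words, and
membership in $T$ is tested in $O(\log K\log n)$ time without probes.
\end{lemma}

\begin{proof}
For $v\in V$, let $L(v)$ consist of the first $K$ vertices found by a
breadth-first search from $v$. If $T$ meets $L(v)$, then $v$ is not lost.

Let names have $\ell=O(\log n)$ bits, and take a prime $p$ with
$2K\ell\le p\le4K\ell$. Let $f_x$ be the polynomial over $\mathbb F_p$ whose
coefficients are the bits of the name $x$. For
$\sigma=(z,b_1,b_0)\in\mathbb F_p^3$ put
\[
 T_\sigma=\bigl\{x\in V(G):\ (b_1f_x(z)+b_0)\bmod p<\lfloor p/(2K)\rfloor\bigr\}.
\]
For uniformly random $\sigma$, each vertex lies in $T_\sigma$ with the same
probability $\alpha\in[\frac1{4K},\frac1{2K}]$. Two distinct polynomials $f_x,f_y$
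agree at fewer than $\ell$ points. So two distinct vertices both lie in $T_\sigma$
with probability at most $\alpha^2+\alpha\ell/p\le\alpha/K$. By
inclusion--exclusion, $T_\sigma$ meets a given set of $K$ vertices with
probability at least $K\alpha-\binom K2\alpha/K\ge K\alpha/2\ge1/8$. By Markov's
inequality, $|T_\sigma|>16N/K$ has probability at most $1/32$. Since
$1/16+1/32<1/8$, for any collection of sets $L(v)$ there is a $\sigma$ such that
$|T_\sigma|\le16N/K$ and $T_\sigma$ meets at least a $1/16$ fraction of them.

Start with $T=\emptyset$. In each round, find such a $\sigma$ for the sets $L(v)$
that $T$ does not yet meet, and add $T_\sigma$ to $T$. Each of the $p^3$ candidates
is tested by one pass with a constant number of counters. After
$\lceil16\ln K\rceil$ rounds at most $N/K$ vertices are lost, and
$|T|=O((N/K)\log K)$.
\end{proof}

Finding the parent of one vertex can already take about $K$ probes. We can afford
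to explore a whole cloud only because the sets $W(v)$ of its vertices overlap. The
next lemma shows that they do so on average, no matter how the forest is cut.

\begin{lemma}\label{lem:overlap}
Let $S_1,\dots,S_q$ be pairwise disjoint subtrees of $F$ without lost vertices.
Then
\[
 \sum_{i=1}^q|W(S_i)|\le(4d+1)Kq+2dN .
\]
\end{lemma}

\begin{proof}
Choose $U\subseteq V$ by taking each vertex independently with probability
$1/(2K)$. Call $v\in V$ \emph{captured} if $\dist(v,U)<\dist(v,T)$. A vertex $v$
that is not lost is captured exactly if $U$ meets $W(v)$. Assign each captured
vertex to the smallest of its nearest vertices in $U$, and let the \emph{cell} of
$u\in U$ be the set of vertices assigned to $u$.

Every nonempty cell is connected. To see this, let $v\ne u$ lie in the cell of
$u$, and take one step from $v$ along a shortest path to $u$. The distance to $U$
drops by one and the distance to $T$ drops by at most one, so the new vertex is
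captured. Its nearest vertices in $U$ include $u$ and are all nearest to $v$ as
well, so it is assigned to $u$.

A child in $F$ is one step farther from $T$ than its parent. Thus children of
captured vertices are captured, and the uncaptured vertices of $S_i$ form a set
$S_i'$ that is empty or connected. Contract each nonempty cell and each nonempty
$S_i'$ to a vertex, and delete all other vertices. The resulting minor has at
most $q+|U|$ vertices. By Lemma~\ref{lem:mader}, its expected number of edges is
at most $d(q+N/(2K))$.

Let $t_i$ be the top of $S_i$, and let $u\in W(S_i)\setminus W(t_i)$. Choose
$v\in S_i$ of minimum depth with $u\in W(v)$. Then the parent $v'$ of $v$ lies in
$S_i$, and $W(v')\subseteq W(v)\setminus\{u\}$. The event $U\cap W(v)=\{u\}$ has
probability at least $\frac1{2K}(1-\frac1{2K})^K\ge\frac1{4K}$. When it occurs,
$v$ lies in the cell of $u$ and $v'$ lies in $S_i'$, so the minor has an edge
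between these two sets. Distinct pairs $(i,u)$ give distinct edges. Therefore
\[
 \frac1{4K}\sum_{i=1}^q\bigl(|W(S_i)|-K\bigr)\le d\Bigl(q+\frac N{2K}\Bigr),
\]
which is the claim.
\end{proof}

A simpler argument of the same kind bounds the number of sets with many
neighbors in a given partition.

\begin{lemma}\label{lem:adjacent}
Let $\PP$ be a partition of $V$ into connected sets. Let $S_1,\dots,S_q$ be
pairwise disjoint connected sets, each contained in a part of $\PP$, such that
every $\Gamma(S_i)$ meets at least $8d+2$ parts. Then $q\le|\PP|$.
\end{lemma}

\begin{proof}
There are at least $(8d+1)q$ pairs $(S_i,X)$ in which $X\in\PP$ is adjacent to
$S_i$ and does not contain it. Mark each part independently with probability
$1/2$. Contract the marked parts and those $S_i$ that lie in unmarked parts, and
delete all other vertices. Each pair becomes an edge of this minor with
probability $1/4$. By Lemma~\ref{lem:mader}, $(8d+1)q/4\le d(q+|\PP|)$, and so
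$q\le|\PP|$.
\end{proof}

\paragraph{Cutting the forest.}
The next lemma turns such average bounds into worst-case bounds. We apply it
with two different cost measures, so we state it abstractly. Consider a rooted
forest in which every vertex has at most $\Delta$ children and a depth in
$\{0,\dots,K-1\}$. The depth of a child exceeds that of its parent by one, but a
root may have any depth. Each vertex carries a set of at most $B$ \emph{items}.
The \emph{cost} of a vertex set is the number of distinct items on its vertices.
A set is \emph{cheap} if its cost is at most $B$, and \emph{expensive} otherwise.
To \emph{inspect} a vertex is to learn its items, depth, parent and children.

\begin{lemma}\label{lem:cut}
Suppose that the forest has $t$ trees and contains no more than $q$ pairwise
disjoint expensive subtrees. Then it has a partition into $O(t+q\log K)$ subtrees,
called parts, with the following properties.
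\begin{enumerate}
\item Every part has cost at most $(\Delta+1)B$.
\item For every part, at most $\Delta$ vertices outside it have their parent in it.
\item The part containing a given vertex can be found by inspecting a set of
vertices of cost $O((\Delta+\log K)B)$, in time polynomial in $K$, $B$ and the size
of this set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_v$ consist of $v$ and all its descendants. Call $v$ \emph{heavy} if $D_v$ is
expensive and \emph{light} otherwise. Ancestors of heavy vertices are heavy. The
\emph{bush} of a heavy vertex $v$ consists of $v$ and the sets $D_u$ of its light
children $u$. The bushes partition the trees that have a heavy root.

A \emph{stretch} is a cheap set $D_u\setminus D_w$, where $w$ is a heavy proper
descendant of $u$ and $\{\dep(u),\dots,\dep(w)-1\}$ is a dyadic interval. Every
vertex on the path from $u$ to the parent of $w$ is heavy. Each of them has
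exactly one heavy child, because its other children and their descendants lie in
a cheap set. So the stretch is the union of the bushes along this path. If two
stretches intersect, their paths share a vertex $x$, and their intervals are
nested. A path is determined by $x$ and its interval, by following parents upward
and unique heavy children downward. Hence the two stretches are nested.

The parts are the trees with a light root, the maximal stretches, and the bushes
that lie in no stretch. They form a partition into subtrees that satisfies (a)
and~(b).

We now count the parts. The heavy vertices $v$ without a heavy child have
disjoint expensive sets $D_v$, so there are at most $q$ of them. Consequently at
most $q$ vertices have two or more heavy children. The vertices with exactly one
heavy child form at most $2q$ maximal paths. Scan the bushes of each such path
from the top and group them into consecutive \emph{runs}, closing a run as soon
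as it becomes expensive. In total at most $q$ runs are closed, so there are at
most $3q$ runs. A run without its last bush is cheap, and splitting its range of
path depths into dyadic intervals splits it into $O(\log K)$ stretches. Every
stretch and every bush lies within one part. So each run meets $O(\log K)$ parts,
and there are $O(t+q\log K)$ parts in all.

It remains to prove (c). We test whether a vertex $x$ is heavy by traversing $D_x$
from the top until the visited set becomes expensive or is all of $D_x$. This
inspects a set of cost at most $2B$. Given $v$, test $v$ and its ancestors in
turn until a heavy vertex $x$ is found. If there is none, the part is the whole
tree. All tests of light vertices stay within one cheap set, so the total cost is
at most $3B$. Testing the children of $x$ gives the bush of $x$, which contains
$v$, at cost $O(\Delta B)$.

For each of the $O(\log K)$ dyadic intervals $I\subseteq\{0,\dots,K-1\}$ containing
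$\dep(x)$, we decide at cost $O(B)$ whether $x$ lies in a stretch with interval
$I$. Climb from $x$ to its ancestor $u$ of depth $\min I$. Give up if there is no
such ancestor or if the climbed path becomes expensive. Traverse $D_u$ from the
top until the visited set $E$ has cost more than $2B$ or equals $D_u$. If the
desired stretch $D_u\setminus D_w$ exists, then in both cases $E\cap D_w$ is
expensive. Moreover, $w$ is the only vertex of depth $\max I+1$ with this
property, since the sets $D_{w'}$ of the other descendants $w'$ of $u$ at that
depth lie in the stretch. So we look for such a vertex $w$ in $E$, and give up if
there is none. If there is one, it is heavy, and one more bounded traversal
decides whether $D_u\setminus D_w$ is cheap. The part of $v$ is the largest stretch
found, or the bush of $x$ if none is found.
\end{proof}

We apply Lemma~\ref{lem:cut} once to limit the number of probes per part, and
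$h+1$ more times to limit the neighborhoods of the parts. Put
$a=(\Delta+1)(\Delta+8d+1)$.

\begin{lemma}\label{lem:chain}
There are partitions $\PP_0,\dots,\PP_{h+1}$ of $V$ into subtrees of $F$, each
refining the previous one, with the following properties. Here $F_i$ denotes the
subforest of $F$ whose trees are the parts of $\PP_i$.
\begin{enumerate}
\item Each $\PP_i$ has $\Ot(N/K)$ parts.
\item Every $X\in\PP_0$ satisfies $|X|\le|A(X)|=\Ot(K)$.
\item For $i\ge1$ and $X\in\PP_i$, the set $\Gamma(X)$ meets at most $a$ parts of
$\PP_{i-1}$, and at most $\Delta$ vertices outside $X$ have their $F_{i-1}$-parent
in $X$.
\item A local procedure returns the part of $\PP_i$ that contains a given vertex,
together with the neighbors, depths and parents of its vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
To obtain $\PP_0$, apply Lemma~\ref{lem:cut} to $F$, with $A(v)$ as the items of $v$
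and $B=(\Delta+1)^3(6d+1)K$. We have $A(v)=\Gamma^3(W(v))$ unless $v$ is a
landmark, and a subtree $S$ contains at most one landmark. Hence
\[
 |A(S)|\le(\Delta+1)^3\bigl(|W(S)|+1\bigr).
\]
So single vertices are cheap, and an expensive subtree $S$ has no lost vertex and
satisfies $|W(S)|\ge(6d+1)K$. By Lemma~\ref{lem:overlap} there are at most $N/K$
pairwise disjoint expensive subtrees. Together with Lemma~\ref{lem:landmarks}
this gives (a) and (b) for $\PP_0$.

We inspect $v$ by a breadth-first search that probes the vertices of $A(v)$. Every
$u\in\Gamma(v)$ has $\rho(u)\le\rho(v)+1$. So the ball $\Gamma^{\rho(u)}(u)$, which
determines the parent of $u$, lies in $A(v)$. The search therefore reveals the
depth, the parent and the children of $v$. Since answers to probes are
remembered, the number of probes is at most the cost of the inspected set, which
is $\Ot(K)$. This proves (d) for $\PP_0$.

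For $i\ge1$, apply Lemma~\ref{lem:cut} to $F_{i-1}$, with the depths inherited from
$F$. The items of $v$ are the parts of $\PP_{i-1}$ that meet $\Gamma(v)$, and
$B=\Delta+8d+1$. This gives (c). By Lemma~\ref{lem:adjacent} there are at most
$|\PP_{i-1}|$ pairwise disjoint expensive subtrees, so
$|\PP_i|=O(|\PP_{i-1}|\log K)$. To inspect $v$, compute the $\PP_{i-1}$-part of each
vertex of $\Gamma(v)$, unless that vertex lies in a part that was already
computed. The number of calls to the procedure for $\PP_{i-1}$ is then the cost of
the inspected set, which is $\Ot(1)$. As $h$ is a constant, (a) and (d) follow by
induction.
\end{proof}

\paragraph{The coarse minor.}
We call the parts of $\PP_h$ \emph{clouds} and the parts of $\PP_{h+1}$
\emph{pieces}. Contracting the clouds could increase the maximum degree, so we
proceed differently. For each pair of adjacent clouds, call the lexicographically
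smallest edge between them a \emph{link}. Let $J$ be the graph on $V$ that consists
of $F_h$ and all links. Each piece $Y$ induces a tree in $J$. The \emph{terminals}
of $Y$ are its top and its vertices that have a $J$-neighbor outside $Y$.

In every piece, keep only the minimal subtree that contains the terminals. Then
suppress every non-terminal vertex of degree two, that is, replace it by an edge
between its neighbors. The result is the \emph{coarse minor} $G'$. Its vertices
are vertices of $G$ and keep their names.

\begin{lemma}\label{lem:minor}
The graph $G'$ is simple and $H$-minor-free, has maximum degree at most $\Delta$,
and has $\Ot(N/K)$ vertices. Moreover:
\begin{enumerate}
\item For each cloud $X$, the set $X\cap V(G')$ is nonempty and connected in $G'$.
\item Two clouds are adjacent in $G$ exactly if an edge of $G'$ joins them.
\item A local procedure decides whether a vertex of $G$ belongs to $G'$ and, if
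so, lists its neighbors in $G'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subdivision of $G'$ is a subgraph of $G$. So $G'$ is $H$-minor-free and its
degrees are at most $\Delta$. Each piece is reduced to a tree that contains its
terminals, and the edges of $J$ between pieces are unchanged. Hence $G'$ is
simple, and (a) and (b) hold.

By Lemma~\ref{lem:chain}(c), a piece $Y$ has at most $\Delta$ children outside $Y$
in $F_h$. The links with an end in $Y$ lead to distinct clouds that meet
$\Gamma(Y)$, so there are at most $a$ of them. Thus $Y$ has at most $1+\Delta+a$
terminals. All other remaining vertices of $Y$ have degree at least three in the
reduced tree, so $Y$ contributes at most $2(1+\Delta+a)$ vertices to $G'$. The
bound on $|V(G')|$ follows from Lemma~\ref{lem:chain}(a).

For (c), check that the given vertex lies in $V$, and compute its piece $Y$ and
the at most $a$ clouds that meet $\Gamma(Y)$. They determine all edges of $J$ with
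an end in $Y$, and hence all vertices of $G'$ in $Y$ and their neighbors.
\end{proof}

\paragraph{Guards.}
A cloud may have about $K$ neighbors, so we cannot afford to cut along its
border. We show that there is always a small cut somewhat farther out.

\begin{lemma}\label{lem:guard}
For every cloud $X$ there are a set $\Omega(X)\supseteq X$ of $\Ot(K)$ vertices and
a set $Z(X)$ of $\Ot(\sqrt K)$ vertices, the \emph{guard} of $X$, such that every
path in $G$ from $X$ to a vertex outside $\Omega(X)$ meets $Z(X)$. A local
procedure computes $Z(X)$ from any vertex of $X$.
\end{lemma}

\begin{proof}
Let $U_h=X$. For $i=h,\dots,1$, let $U_{i-1}$ be the union of the parts of
$\PP_{i-1}$ that meet $\Gamma(U_i)$. By Lemma~\ref{lem:chain}(c), $U_i$ is a union
of at most $a^{h-i}$ parts of $\PP_i$. Put $\Omega=\Omega(X)=A(U_0)$. Then
$X\subseteq U_0\subseteq\Omega$, and $|\Omega|=\Ot(K)$ by
Lemma~\ref{lem:chain}(b). Let $Z(X)$ be a smallest vertex set that meets all paths
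from $X$ to $\Gamma(\Omega)\setminus\Omega$. We find $\Omega$ with $\Ot(1)$ calls to
the procedures of Lemma~\ref{lem:chain} and $\Ot(K)$ further probes, and then
find $Z(X)$ by a maximum-flow computation. By Menger's theorem, it remains to
show that every family of pairwise disjoint paths from $X$ to $V\setminus\Omega$
has $\Ot(\sqrt K)$ members.

Let $R=\lceil\sqrt K\rceil$. Call a path of the family \emph{deep} if it contains a
vertex $v\in U_0$ with $\dep(v)\ge R$, and \emph{shallow} otherwise. For such a
vertex $v$ we have $\Gamma^R(v)\subseteq A(v)\subseteq\Omega$. A deep path ends
outside $\Omega$, so it has at least $R$ vertices in $\Omega$. Hence at most
$|\Omega|/R=\Ot(\sqrt K)$ paths are deep.

To count the shallow paths, consider the disjoint \emph{layers}
$U_{i-1}\setminus U_i$ for $i=1,\dots,h$. Since $\Gamma(U_i)\subseteq U_{i-1}$,
every path of the family meets every layer. The forest $F_{i-1}$ restricted to
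the $i$th layer has few trees. Indeed, the top of such a tree is either the top
of a part of $\PP_{i-1}$ in $U_{i-1}$ or has its $F_{i-1}$-parent in $U_i$. By
Lemma~\ref{lem:chain}(c), the number of these trees is at most
$a^{h-i+1}+\Delta a^{h-i}\le2a^h$. So there are at most $(2a^h)^h=\Ot(1)$ ways to
choose one tree $Y_i$ in each layer. It suffices to show that, for each choice,
only $O(R)$ shallow paths meet all of $Y_1,\dots,Y_h$.

Among these paths, discard the at most $h$ that contain the top of some $Y_i$, and
let $m$ paths remain. For a remaining path $\pi$ and an index $i$, take a vertex
of $\pi$ in $Y_i$ of minimum depth. Call the set of its proper ancestors in $Y_i$
the \emph{$i$th stem} of $\pi$. This stem is connected, contains the top of $Y_i$,
and is disjoint from $\pi$ but adjacent to it. It has fewer than $R$ vertices,
because $\pi$ is shallow and $Y_i\subseteq U_0$.

Say that two paths \emph{conflict} if one of them meets a stem of the other. The
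stems of one path meet at most $hR$ paths, so the conflict graph has average
degree at most $2hR$. Suppose that $m\ge h(2hR+1)$. By Tur\'an's bound there are
$h$ paths without a conflict among them. For each $i$, the union of their $i$th
stems is a connected subset of $Y_i$ that avoids all $h$ paths and is adjacent to
each of them. These $h$ unions and the $h$ paths form a $K_{h,h}$ minor of $G$, a
contradiction. Thus $m<h(2hR+1)$.
\end{proof}

\section{Applications: Separators}\label{sec:sep}

We now iterate the coarsening and translate a trivial separator of the last
graph back to the input. Put $\Lambda=\lceil\Delta\log K\rceil^c$, where the
integer $c$ depends only on $H$ and is so large that, in
Section~\ref{sec:framework}, every local procedure makes at most $\Lambda K$
probes and
\[
 |V(G')|\le\Lambda N/K,\qquad|\Omega(X)|\le\Lambda K,\qquad
 |Z(X)|\le\Lambda\sqrt K .
\]
The next lemma performs the translation for one level.

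\begin{lemma}\label{lem:lift}
Let $r\ge1$, let $S'$ be an $r$-separator of $G'$, and let $S$ be the union of the
guards of the clouds that meet $S'$. Then $S$ is a $(\Lambda Kr)$-separator of $G$.
\end{lemma}

\begin{proof}
Let $C$ be a component of $G-S$. If $C$ lies in a small component of $G$, then
$|C|<K$. If $C$ meets a cloud $X$ that meets $S'$, then $C$ avoids $Z(X)$, so
$C\subseteq\Omega(X)$ and $|C|\le\Lambda K$. Otherwise, by
Lemma~\ref{lem:minor}(a) and (b), the vertices of $G'$ in the clouds that meet $C$
induce a connected subgraph of $G'-S'$, to which each of these clouds contributes
at least one vertex. So $C$ meets at most $r$ clouds, and each has at most
$\Lambda K$ vertices.
\end{proof}

Let $G_0$ be the $n$-vertex input graph and let $G_{i+1}$ be the coarse minor of
$G_i$. By Lemma~\ref{lem:minor}, all these graphs are $H$-minor-free and have
maximum degree at most $\Delta$. So the same $\Lambda$ serves at every level, and
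$G_i$ has $n_i\le n(\Lambda/K)^i$ vertices. In what follows, the exponents written
as $O(1)$ in $K^{O(1)}$ and $(K\log n)^{O(1)}$ depend only on $H$.

\begin{lemma}\label{lem:hierarchy}
Let $j=O(\log n)$. After preprocessing in time $n\Lambda^{2j}(K\log n)^{O(1)}$, we
can do the following for every $i\le j$.
\begin{enumerate}
\item Probe $G_i$, or run a local procedure on $G_{i-1}$, in time
$(\Lambda K)^i(K\log n)^{O(1)}$.
\item Make a pass over $G_i$ in time $n\Lambda^{2i}(K\log n)^{O(1)}$.
\end{enumerate}
The preprocessing and these operations use $(j+1)K^{O(1)}$ words.
\end{lemma}

\begin{proof}
Suppose that the landmarks of $G_0,\dots,G_{i-1}$ have been chosen. By
Lemma~\ref{lem:minor}(c), a probe of $G_i$ is a local procedure on $G_{i-1}$, whose
probes we answer recursively. The time $t_i$ for (a) satisfies $t_0=O(\Delta)$ and
$t_i\le\Lambda K\,t_{i-1}+K^{O(1)}\log n$. Summing a geometric series gives (a).
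Consequently
\begin{equation}\label{eq:cancel}
 n_kt_k\le n\Lambda^{2k}(K\log n)^{O(1)}\qquad\text{for all }k\le i.
\end{equation}

To enumerate $V(G_i)$, go through the vertices of $G_0$. Test each for membership
in $G_1,\dots,G_i$ in this order, and stop at the first failure. The test for
$G_{k+1}$ is a local procedure on $G_k$ and is run $n_k$ times. A pass additionally
runs $n_i$ local procedures on $G_i$. As $\Lambda K=K^{O(1)}$, (b) follows
from~\eqref{eq:cancel}.

By Lemma~\ref{lem:landmarks}, $(K\log n)^{O(1)}$ passes over $G_i$ now yield its
landmarks. Doing this for $i=0,\dots,j-1$ completes the preprocessing. At any
moment, each level holds the description of its landmarks and a constant number
of active procedures, which take $K^{O(1)}$ words.
\end{proof}

\begin{theorem}\label{thm:tradeoff}
Let $G$ be an $n$-vertex $H$-minor-free graph of maximum degree at most $\Delta$,
let $\Delta\le K\le n$, and let $j=O(\log n)$. We can list a
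$(\Lambda K)^j$-separator of $G$ of size at most $n(\Lambda^2/\sqrt K)^j$ in time
$n\Lambda^{2j}(K\log n)^{O(1)}$ using $(j+1)K^{O(1)}$ words.
\end{theorem}

\begin{proof}
Enumerate $V(G_j)$ and \emph{expand} each vertex at level $j$. To expand $v$ at
level $i\ge1$, compute the guard of the cloud of $G_{i-1}$ that contains $v$, and
expand each of its vertices at level $i-1$. To expand $v$ at level $0$, output it.

The set $V(G_j)$ is a $1$-separator of $G_j$. By Lemma~\ref{lem:lift} and
induction, the vertices expanded at level $i$ form a
$(\Lambda K)^{j-i}$-separator of $G_i$. There are at most
$n(\Lambda/K)^j(\Lambda\sqrt K)^{j-i}$ expansions at level $i$. For $i=0$ this is
the claimed size. Multiplying this number by $(\Lambda K)^i$ gives at most
$n\Lambda^{2j}$, so the time bound follows from Lemma~\ref{lem:hierarchy}. The
recursion stores one guard per level.
\end{proof}

There are two natural ways to choose the parameters: many levels with a constant
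$K$, or a constant number of levels with a large $K$.

\begin{theorem}\label{thm:sep}
Fix $H$, $\Delta$ and $\eps>0$. Let $G$ be an $n$-vertex $H$-minor-free graph of
maximum degree at most $\Delta$, and let $2\le r\le n$. In time
$nr^\eps\log^{O(1)}n$ we can list an $r$-separator of $G$
\begin{enumerate}
\item of size $O(n/r^{1/2-\eps})$ using $O(\log r\log n)$ bits, or
\item of size $O((n/\sqrt r)\log^{c'}r)$ using $O(r^\eps\log n)$ bits, where $c'$
depends only on $H$ and $\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $r$ exceeds a suitable constant, since otherwise we can list
all vertices.

For (a), choose a constant $K\ge\Delta$ with $\Lambda\le K^{\eps/3}$, and let $j$ be
the largest integer with $(\Lambda K)^j\le r$. Then $j=O(\log r)$ and
$\Lambda^j\le r^{\eps/3}$. By the maximality of $j$ we have
$K^{-j}=O(\Lambda^j/r)$. The size in Theorem~\ref{thm:tradeoff} is therefore
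$O(n\Lambda^{5j/2}/\sqrt r)=O(n/r^{1/2-\eps})$. The bounds on time and space follow
from the same theorem.

For (b), let $j$ be a constant, and let $K$ be the largest integer with
$(\Lambda K)^j\le r$. Then $\Lambda=O(\log^cr)$, and the maximality of $K$ gives
$K^{-j}=O(\log^{cj}r/r)$. This yields the size bound with $c'=5cj/2$. Since
$K\le r^{1/j}$, a sufficiently large $j$ makes the factors $K^{O(1)}$ in
Theorem~\ref{thm:tradeoff} at most $r^\eps$.
\end{proof}

Taking $r=n/2$ and replacing $\eps$ by $\eps/2$ gives our main result for graphs of
bounded degree.

\begin{corollary}\label{cor:balanced}
Fix $H$, $\Delta$ and $\eps>0$. For an $n$-vertex $H$-minor-free graph of maximum
degree at most $\Delta$, we can list a balanced separator of size
$O(n^{1/2+\eps})$ in $O(n^{1+\eps})$ time using $O(\log^2n)$ bits. With $O(n^\eps)$
bits we can list one of size $\sqrt n\log^{O(1)}n$ in the same time.
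\end{corollary}

\section{Applications: Connectivity and Spanning Forests}\label{sec:conn}

The coarse minor preserves separators only approximately, but it preserves
connectivity exactly. The same hierarchy therefore gives the next theorem.

\begin{theorem}\label{thm:conn}
Fix $H$, $\Delta$ and $\eps>0$. For an $n$-vertex $H$-minor-free graph of maximum
degree at most $\Delta$, we can decide whether two given vertices are connected,
count the components, and output each edge of a spanning forest exactly once,
in $O(n^{1+\eps})$ time using $O(\log^2n)$ bits.
\end{theorem}

\begin{proof}
Choose a constant $K\ge\Delta$ with $K\ge2\Lambda$ and
$\Lambda\le(K/\Lambda)^{\eps/3}$. Let $j$ be the least integer with
$(K/\Lambda)^j\ge n$. Then $j=O(\log n)$ and $\Lambda^{2j}=O(n^{2\eps/3})$, and $G_j$
has at most one vertex. By Lemma~\ref{lem:hierarchy}, the preprocessing and a
pass over each $G_i$ fit within the claimed bounds.

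By Lemma~\ref{lem:minor}(a) and (b), the components of $G_{i+1}$ correspond
bijectively to the components of $G_i$ that are not small. To count the
components of $G_0$, we count the small components at all levels, each at its
smallest vertex. To decide whether $s$ and $t$ are connected in $G_i$, check
whether one of them lies in a small component. If so, a search of that component
gives the answer. Otherwise replace $s$ and $t$ by the tops of their pieces, which
are vertices of $G_{i+1}$, and continue there.

For the spanning forest, let $J_i$ be the graph $J$ constructed from $G_i$. It
arises from a subdivision of $G_{i+1}$ by attaching trees, and it contains a
connected spanning subgraph of every component of $G_i$ that is not small. Each
edge $e$ of $G_{i+1}$ corresponds to a path in $J_i$. Let the \emph{representative}
of $e$ be the edge of this path at the smaller end of $e$. Put $E_j=\emptyset$. For
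$i<j$, let $E_i$ consist of
\begin{enumerate}[label=(\roman*)]
\item the breadth-first search tree of each small component of $G_i$, grown from
its smallest vertex,
\item the edges of $J_i$ that are not representatives, and
\item the representatives of the edges in $E_{i+1}$.
\end{enumerate}
Suppose that $E_{i+1}$ is a spanning forest of $G_{i+1}$. Items (ii) and (iii)
amount to deleting from $J_i$ one edge on the path of each $e\notin E_{i+1}$. This
destroys all cycles and keeps the components, so $E_i$ is a spanning forest of
$G_i$.

Every edge of $E_0$ arises in exactly one way from an edge of type (i) or (ii) at
some level $i$, by taking representatives $i$ times. The edges of these two types
at a vertex, as well as the representative of an edge, are found locally as in
the proof of Lemma~\ref{lem:minor}(c). We list these edges at their smaller ends
during a pass over $G_i$, and translate each of them down to $G_0$. By
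Lemma~\ref{lem:hierarchy}(a), a translation takes $(\Lambda K)^i\log^{O(1)}n$ time.
There are at most $n_i$ translations from level $i$, so their total time is within
the claimed bound.
\end{proof}

\section{Generalizing to Graphs of Unbounded Degree}\label{sec:general}

We call a graph \emph{embedded} if each adjacency array lists the edges in their
cyclic order in a drawing without crossings on a fixed surface. We assume that
each entry has a crosspointer to the entry for the same edge at its other end.
For such graphs the usual splitting of vertices removes the degree bound.

\begin{theorem}\label{thm:embedded}
Fix a surface and $\eps>0$. Theorem~\ref{thm:sep} and
Corollary~\ref{cor:balanced} hold for all graphs embedded in this surface,
regardless of their degrees. In particular, for every embedded planar graph we
can list a balanced separator of size $O(n^{1/2+\eps})$ in $O(n^{1+\eps})$ time
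using $O(\log^2n)$ bits. Within the same bounds we can decide $s$-$t$ connectivity
and count the components of an embedded graph.
\end{theorem}

\begin{proof}
Define a graph $G^*$ by replacing each vertex $v$ with a path $(v,1),\dots,(v,k)$,
where $k=\max\{1,\deg v\}$. If an edge has position $i$ in the array of $u$ and
position $i'$ in the array of $v$, join $(u,i)$ to $(v,i')$. Drawing each path along
a small circle around its vertex embeds $G^*$ in the same surface. By Euler's
formula, $G^*$ has $O(n)$ vertices and excludes a fixed complete graph as a minor.
Its maximum degree is at most three. We can probe it in constant time and
enumerate it in linear time, so our algorithms can run on $G^*$.

The components of $G$ and $G^*$ correspond bijectively, which settles
connectivity. To list an $r$-separator $S$ of $G$, list an $r$-separator $S^*$ of
$G^*$ and output $v$ for each $(v,i)$. The path of a vertex outside $S$ avoids
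$S^*$. So the paths of the vertices in a component $C$ of $G-S$ form a connected
subgraph of $G^*-S^*$ with at least $|C|$ vertices. Hence $|C|\le r$. For a
balanced separator take $r=n/2$.
\end{proof}

Without an embedding, splitting vertices can create large clique minors. However,
$\Lambda$ depends only polynomially on $\Delta$, so our framework directly covers
all subpolynomial degrees.

\begin{theorem}\label{thm:subpoly}
Fix $H$. For an $n$-vertex $H$-minor-free graph of maximum degree $n^{o(1)}$, we can
list a balanced separator of size $n^{1/2+o(1)}$, and solve the problems of
Theorem~\ref{thm:conn}, in $n^{1+o(1)}$ time using $n^{o(1)}$ bits.
\end{theorem}

\begin{proof}
Put $\beta=\sqrt{\log n\cdot\log(\Delta\log n)}$ and $K=2^{\lceil\beta\rceil}$. Then
$\beta=o(\log n)$ and $\log\Lambda=O(\log(\Delta\log n))=o(\beta)$. In particular,
$\Delta\le K\le n$ for large $n$. For the separator, apply
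Theorem~\ref{thm:tradeoff} with the largest $j$ such that $(\Lambda K)^j\le n/2$.
For the other problems, run the algorithms of Theorem~\ref{thm:conn} with the
least $j$ such that $(K/\Lambda)^j\ge n$. In both cases $j=O((\log n)/\beta)$, and so
$\Lambda^j=2^{O(\beta)}$. The time is $n2^{O(\beta)}$ and the space is
$2^{O(\beta)}$ bits. In the first case $K^{-j}\le2^{O(\beta)}/n$, so the separator
has size at most $\sqrt n\,2^{O(\beta)}$.
\end{proof}

It remains open whether almost linear time and polylogarithmic space suffice for
$H$-minor-free graphs of arbitrary degree, and whether the separator size can be
reduced to $O(\sqrt n)$ within these bounds.

\begin{thebibliography}{99}
\small

\bibitem{AST}
N.~Alon, P.~Seymour, and R.~Thomas.
A separator theorem for nonplanar graphs.
\emph{J. Amer. Math. Soc.}, 3(4):801--808, 1990.

\bibitem{Ashida}
R.~Ashida, T.~Imai, K.~Nakagawa, A.~Pavan, N.~V. Vinodchandran, and O.~Watanabe.
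A sublinear-space and polynomial-time separator algorithm for planar graphs.
ECCC report TR19-091, 2019.

\bibitem{BR}
G.~Barnes and W.~L. Ruzzo.
Undirected $s$-$t$ connectivity in polynomial time and sublinear space.
\emph{Comput. Complexity}, 6(1):1--28, 1996.

\bibitem{BKLLM}
\'E.~Bonnet, T.~Korhonen, H.~Le, J.~Li, and T.~Masa\v{r}\'{\i}k.
Separator theorem for minor-free graphs in linear time.
Preprint, 2025.

\bibitem{CW}
J.~L. Carter and M.~N. Wegman.
Universal classes of hash functions.
\emph{J. Comput. Syst. Sci.}, 18(2):143--154, 1979.

\bibitem{CS}
K.~L. Clarkson and P.~W. Shor.
Applications of random sampling in computational geometry, II.
\emph{Discrete Comput. Geom.}, 4:387--421, 1989.

\bibitem{CKM}
V.~Cohen-Addad, P.~N. Klein, and C.~Mathieu.
Local search yields approximation schemes for $k$-means and $k$-median in
Euclidean and minor-free metrics.
arXiv:1603.09535, 2016.

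\bibitem{EHK}
A.~Elmasry, T.~Hagerup, and F.~Kammer.
Space-efficient basic graph algorithms.
In \emph{Proc. STACS}, pages 288--301, 2015.

\bibitem{Fred}
G.~N. Frederickson.
Fast algorithms for shortest paths in planar graphs, with applications.
\emph{SIAM J. Comput.}, 16(6):1004--1022, 1987.

\bibitem{GM}
H.~Gazit and G.~L. Miller.
A parallel algorithm for finding a separator in planar graphs.
In \emph{Proc. FOCS}, pages 238--248, 1987.

\bibitem{GJT}
C.~Gupta, R.~Jain, and R.~Tewari.
Time space optimal algorithm for computing separators in bounded genus graphs.
arXiv:2005.06419, 2020.

\bibitem{HKM}
N.~Hammer, F.~Kammer, and J.~Meintrup.
Space-efficient graph coarsening with applications to succinct planar encodings.
arXiv:2205.06128, 2022.

\bibitem{HKNO}
A.~Hassidim, J.~A. Kelner, H.~N. Nguyen, and K.~Onak.
Local graph partitions for approximation and testing.
In \emph{Proc. FOCS}, pages 22--31, 2009.

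\bibitem{Imai}
T.~Imai, K.~Nakagawa, A.~Pavan, N.~V. Vinodchandran, and O.~Watanabe.
An $O(n^{1/2+\epsilon})$-space and polynomial-time algorithm for directed planar
reachability.
In \emph{Proc. CCC}, pages 277--286, 2013.

\bibitem{IO}
T.~Izumi and Y.~Otachi.
Sublinear-space lexicographic depth-first search for bounded treewidth graphs and
planar graphs.
In \emph{Proc. ICALP}, pages 67:1--67:17, 2020.

\bibitem{Kosowski}
A.~Kosowski.
Faster walks in graphs: A $\tilde O(n^2)$ time-space trade-off for undirected
$s$-$t$ connectivity.
In \emph{Proc. SODA}, 2013.

\bibitem{KSS}
A.~Kumar, C.~Seshadhri, and A.~Stolman.
Random walks and forbidden minors III: $\mathrm{poly}(d\epsilon^{-1})$-time
partition oracles for minor-free graph classes.
In \emph{Proc. FOCS}, 2021.

\bibitem{LL}
C.~Lenzen and R.~Levi.
A centralized local algorithm for the sparse spanning graph problem.
In \emph{Proc. ICALP}, 2018. arXiv:1703.05418.

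\bibitem{LT}
R.~J. Lipton and R.~E. Tarjan.
A separator theorem for planar graphs.
\emph{SIAM J. Appl. Math.}, 36(2):177--189, 1979.

\bibitem{Mader}
W.~Mader.
Homomorphieeigenschaften und mittlere Kantendichte von Graphen.
\emph{Math. Ann.}, 174:265--268, 1967.

\bibitem{Meintrup}
J.~Meintrup.
Breadth-first search in succinct planar graphs.
arXiv:2607.06221, 2026.

\bibitem{Nisan}
N.~Nisan.
$\mathrm{RL}\subseteq\mathrm{SC}$.
\emph{Comput. Complexity}, 4(1):1--11, 1994.

\bibitem{Reingold}
O.~Reingold.
Undirected connectivity in log-space.
\emph{J. ACM}, 55(4):17:1--17:24, 2008.

\end{thebibliography}
\end{document}
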